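\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\weakcs}{\overset{*}{\rightharpoonup}}
\newcommand{\res}{\mathbin{\vrule height 7pt width .5pt\vrule height .5pt width 6pt}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Buckle-driven delamination]{A cohesive sharp-interface limit for buckle-driven delamination of thin films}
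\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Delamination, von K\'arm\'an plates, functions of bounded deformation, $\Gamma$-convergence}

\begin{abstract}
We determine the $\Gamma$-limit of the energy of a compressed von K\'arm\'an film which can buckle and debond from a rigid substrate. The debonded region concentrates on a network of lines. The limit displacement is free of stress and jumps only in the normal direction, and its energy is of Barenblatt type, with density $3(2\pi^2)^{1/3}|[u]|^{1/3}$. The result holds for all limit displacements, with no regularity assumption, throughout the range of parameters between the flat regime and the regime dominated by the boundary. The main tool is an approximation theorem for such displacements by locally finite networks, proved by discretizing an associated martingale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

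\noindent A thin film under tension fails by transverse cracking and by sliding off its substrate. Under compression it lifts off along narrow blisters, which often form networks \cite{HS,GO}. Reduced variational models for the first situation were proposed in \cite{LBBBHM} and analyzed by Babadjian and Henao \cite{BH}. The energy in \cite{BH} contains a bending term, an elastic foundation, and the area of a delamination set which includes every point where the film leaves the substrate. Since that theory is geometrically linear, in-plane loads never lift the film. If the von K\'arm\'an coupling is restored, and an uncracked film is subjected to an isotropic compressive misfit, the energy becomes, up to material constants,
\begin{multline}\label{eq:E}
\mathcal E(u,w,\Delta)=\int_\omega\Big|e(u)+\frac12\nabla w\otimes\nabla w-I\Big|^2\dd x+\sigma^2\int_\omega|\nabla^2w|^2\dd x\\
+k_*\int_{\omega\setminus\Delta}|u|^2\dd x+\gamma\,|\Delta|.
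\end{multline}
Here $\omega\subset\R^2$ is the basis of the film, $u$ is the in-plane displacement, $w\ge0$ is the deflection, and $\Delta\supset\{w>0\}$ is the delamination set. The parameter $\sigma$ is the rescaled thickness, $\gamma$ is the toughness of the interface, and $k_*\geq0$ is the stiffness of the foundation.

A central aim of \cite{BH} is to derive cohesive energies, which depend on the size of a displacement jump, from elasticity and Griffith's criterion. We show that buckling produces such an energy, and that it governs the delamination pattern. In the range
\begin{equation}\label{eq:range}
\sigma^{1/2}\ll\gamma\ll\sigma^{-1},
\end{equation}
the functionals $(\sigma\gamma)^{-2/3}\mathcal E$ $\Gamma$-converge to
$$
F_0(u)=3(2\pi^2)^{1/3}\int_{J_u}|[u]|^{1/3}\dd\HH^1+k\int_\omega|u|^2\dd x
$$
(Theorem \ref{thm:main}). The limit is finite on special functions of bounded deformation which release the misfit entirely, $e(u)=I$, and whose jumps are normal to $J_u$ and compressive. A jump of size $b$ stands for a blister which stores the excess length $b$. The theorem gives the asymptotics of the minimal energy with its exact constant, the convergence of minimizers, and the width of the blisters (Corollary \ref{cor:main}).

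Previous rigorous work on \eqref{eq:E} concerns bounds on the order of the minimal energy. For $\gamma=k_*=0$ this order is $\sigma$ \cite{BCDM,JS}. For $k_*=0$ and a rectangle clamped on one side, Bourne, Conti and M\"uller \cite{BCM} proved in the range \eqref{eq:range} a lower bound of order $(\sigma\gamma)^{2/3}$. Their upper bounds, of order $(\sigma\gamma)^{2/5}$ and $\sigma^{1/2}\gamma^{5/8}$, come from laminates and branching tubes. Our recovery sequences for a rectangle are admissible in their problem, so those patterns are not optimal in that range. Bedrossian and Kohn \cite{BK} constructed square lattices of blisters on a compliant substrate. To our knowledge, no $\Gamma$-limit has been identified for this problem.

The cube root is the classical energy of a one-dimensional Euler blister, and the lower bound follows by slicing. The difficulty is the upper bound. A displacement of finite limit energy may jump on a dense set of infinite length, and it may rotate between its jumps, so that it has no potential. The membrane energy is so stiff that any approximation must satisfy the constraints exactly. Density theorems in $SBD$ such as \cite{C} do not preserve them. The same is true of the polyhedral approximation of chains with concave weights \cite{W,CDMS}, which deals with a first order constraint.

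Our approach is to regard the jump as a positive stress $\Sigma$ with $\dv\dv\Sigma=0$, that is, as the occupation measure of a martingale. Observing this martingale at suitable random times gives a Markov chain, and the transitions of the chain form an exactly compatible network (Proposition \ref{prop:approx}). The link between second order divergence constraints and martingale transport also appears in \cite{BB}. The blisters along the network are then built from piecewise affine isometries, whose folds are smoothed by minimal ridges \cite{L,V,CM}. We borrow this strategy from \cite{BK}, where it is carried out for a right-angled crossing. Here junctions of any degree, with rotating faces, are needed.

We take the plate model \eqref{eq:E} as the starting point, and we assume that $\omega$ is convex and that the film is clamped on $\partial\omega$. The two borderline cases of \eqref{eq:range} are not treated.

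\medskip

Section \ref{sec:2} fixes notation, and Section \ref{sec:3} states the results. Compactness and the lower bound are proved in Section \ref{sec:4}, the approximation by networks in Section \ref{sec:5}, and the upper bound in Section \ref{sec:6}.

\section{Notation and preliminaries}\label{sec:2}

\noindent We write $a\odot b=\frac12(a\otimes b+b\otimes a)$, and $\cof A=(\tr A)I-A$ for a symmetric $2\times2$ matrix $A$. Lebesgue measure is denoted by $\LL^2$ or $|\cdot|$, and the Dirac mass at $x$ by $\boldsymbol\delta_x$. The von K\'arm\'an strain is
$$S(u,w):=e(u)+\tfrac12\nabla w\otimes\nabla w.$$

\subsection{Functions of bounded deformation}

For $u\in BD(\R^2)$ we denote by $Eu$ the distributional strain, by $e(u)$ its density, by $J_u$ the jump set, by $\nu_u$ its normal, and by $[u]$ the jump. We have $u\in SBD(\R^2)$ when $Eu=e(u)\LL^2+[u]\odot\nu_u\,\HH^1\res J_u$. We use three standard facts.
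\begin{itemize}
\item Fields supported in a fixed compact set, with $|Eu|(\R^2)$ bounded, form a relatively compact subset of $L^1$ \cite{T}.
\item Let $\xi$ be a unit vector. On almost every line parallel to $\xi$, the function $u\cdot\xi$ is $BV$, its derivative has density $e(u)\xi\cdot\xi$, and its jumps are $[u]\cdot\xi$ at the points of $J_u$. If these slices are $SBV$ for every $\xi$, then $u\in SBD$ \cite[Theorem 4.5, Proposition 4.7]{ACDM}.
\item (Saint-Venant) We have $\dv\dv\cof Eu=0$. Conversely, let $\Sigma$ be a symmetric matrix measure supported in a compact convex set $D$, with $\dv\dv\Sigma=0$. Then $\Sigma=\cof Ez$ for some $z\in BD(\R^2)$ supported in $D$.
\end{itemize}

\subsection{Cable measures}

A \emph{cable measure} is a finite measure $\Sigma=b\,\tau\otimes\tau\,\HH^1\res J$, where $J$ is countably rectifiable with unit tangent $\tau$, and the weight $b$ is nonnegative. Its cost is
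$$\WW(\Sigma):=\int_Jb^{1/3}\dd\HH^1.$$
Sums of cable measures are cable measures, and $\WW$ is subadditive. For $x,y\in\R^2$ let
$$V_{xy}:=\int_0^1(1-s)\,(y-x)\otimes(y-x)\,\boldsymbol\delta_{x+s(y-x)}\dd s .$$
A \emph{wedge} is a measure $\lambda V_{xy}$ with $\lambda\geq0$. Its weight decreases linearly from $\lambda|y-x|$ at $x$ to $0$ at $y$. For $g\in C^2(\R^2)$,
\begin{equation}\label{eq:wedge}
\langle V_{xy},\nabla^2g\rangle=g(y)-g(x)-\nabla g(x)\cdot(y-x),\qquad \WW(\lambda V_{xy})\le\lambda^{1/3}|y-x|^{4/3}.
\end{equation}

\section{Description of the problem}\label{sec:3}

\subsection{The rescaled energy}

Let $\omega\subset\R^2$ be bounded, open and convex. A triple $(u,w,\Delta)$ is \emph{admissible} if $u\in H^1_0(\omega;\R^2)$, $w\in H^2_0(\omega)$, $w\ge0$, and $\Delta\subset\omega$ is a Borel set containing $\{w>0\}$. The functions $u$ and $w$ are extended by zero. Set
$$\Lambda:=(\sigma\gamma)^{-2/3},\qquad\delta:=(\sigma^2/\gamma)^{1/3},\qquad k:=\Lambda k_*,$$
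so that $\Lambda\sigma^2=\delta^2$ and $\Lambda\gamma=1/\delta$. We keep $k\ge0$ fixed and consider sequences of parameters with
\begin{equation}\label{eq:regime}
\Lambda_n\to\infty,\qquad\Lambda_n\delta_n^2\to0.
\end{equation}
This is the precise meaning of \eqref{eq:range}. The energy $\Lambda_n\mathcal E$ is then
$$
F_n(u,w,\Delta):=\int_\omega\Big[\Lambda_n|S(u,w)-I|^2+\delta_n^2|\nabla^2w|^2\Big]\dd x+\frac{|\Delta|}{\delta_n}+k\int_{\omega\setminus\Delta}|u|^2\dd x.
$$

\subsection{The limit model}

Let $\UU$ be the set of all $u\in SBD(\R^2)$ such that $u=0$ a.e.\ outside $\omega$, $e(u)=I$ a.e.\ in $\omega$, and
$$[u]=-b\,\nu_u\ \text{ with }b>0\ \ \HH^1\text{-a.e. on }J_u,\qquad\int_{J_u}b^{1/3}\dd\HH^1<\infty.$$
Jumps on $\partial\omega$ are allowed. If $u\in\UU$, the field $v=x-u$ satisfies $Ev\ge0$. It is therefore monotone, and it equals $x$ outside $\omega$. Hence $\UU$ is bounded in $L^\infty$. We associate with $u$ the cable measure
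$$\Sigma_u:=\cof\big(I\,\LL^2\res\omega-Eu\big)=b\,\tau\otimes\tau\,\HH^1\res J_u,$$
which satisfies $\dv\dv\Sigma_u=0$ in $\omega$. With $c_0:=3(2\pi^2)^{1/3}$, the limit energy is
$$F_0(u):=c_0\WW(\Sigma_u)+k\int_\omega|u|^2\dd x,\qquad u\in\UU.$$

\begin{theorem}\label{thm:main}
Assume \eqref{eq:regime}. Then
\begin{itemize}
\item if $(u_n,w_n,\Delta_n)$ are admissible and have bounded energy, then $(u_n)$ is relatively compact in $L^1$. If moreover $u_n\to u$ in $L^1$, then $u\in\UU$ and
$$F_0(u)\le\liminf_{n\to\infty}F_n(u_n,w_n,\Delta_n);$$
\item for every $u\in\UU$ there are admissible triples such that $u_n\to u$ in $L^1$ and
$$F_0(u)=\lim_{n\to\infty}F_n(u_n,w_n,\Delta_n).$$
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
The functional $F_0$ has a positive minimum on $\UU$, and
$$\inf\mathcal E=\big(\min_\UU F_0+o(1)\big)(\sigma\gamma)^{2/3}.$$
If $F_n(u_n,w_n,\Delta_n)-\inf F_n\to0$, then along a subsequence $u_n$ converges to a minimizer $u$ of $F_0$, and
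$$\delta_n^{-1}\LL^2\res\Delta_n\weakcs\big(16\pi^2|[u]|\big)^{1/3}\HH^1\res J_u.$$
\end{corollary}

The range cannot be enlarged. If $\Lambda_n$ is bounded, the flat state has bounded energy although $0\notin\UU$. If $\Lambda_n\delta_n^2\to\infty$ and $\Lambda_n\geq1$, the lower bound of order $\sigma$ in \cite{BCDM,BCM} shows, for a square, that $\inf F_n\to\infty$.

\section{Concentration of the delamination set}\label{sec:4}

\noindent The first part of Theorem \ref{thm:main} follows from the next proposition. The foundation term is handled by Fatou's lemma, since $|\Delta_n|\to0$.

\begin{proposition}\label{prop:lower}
Let $\Lambda_n\to\infty$ and $\delta_n\to0$, and let $F_n(u_n,w_n,\Delta_n)$ be bounded. Up to a subsequence, $u_n\to u\in\UU$ in $L^1$ and
$$\big(\delta_n^2|\nabla^2w_n|^2+\delta_n^{-1}\chi_{\Delta_n}\big)\LL^2\weakcs\mathfrak m\ge c_0|[u]|^{1/3}\HH^1\res J_u.$$
\end{proposition}

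\begin{proof}
{\bf Step 1. Compactness.} We have $R_n:=S(u_n,w_n)-\chi_\omega I\to0$ in $L^2$. Taking the trace and using $\int\dv u_n=0$, we find $\frac12\int|\nabla w_n|^2\to2|\omega|$. Hence $e(u_n)$ is bounded in $L^1$. Along a subsequence, $u_n\to u\in BD(\R^2)$ in $L^1$, with $Eu\le I\LL^2\res\omega$, and the limit $\mathfrak m$ exists. We may assume that $\sum_n(\|u_n-u\|_{L^1}+\|R_n\|_{L^2}^2)<\infty$. Then, for each unit vector $\xi$, we have $u_n\to u$ in $L^1$ and $R_n\to0$ in $L^2$ on almost every line parallel to $\xi$.

{\bf Step 2. One line.} Fix such a line, on which $w_n\in H^2$, and a continuous function $f>0$. Let $G$ be a component of $\{w_n>0\}$ on the line, and put $b_G=\frac12\int_G(w_n')^2$. The function $w_n'$ vanishes at the endpoints of $G$ and has zero mean on $G$. By Wirtinger's inequality,
\begin{equation}\label{eq:euler}
\delta_n^2\int_G(w_n'')^2+\frac{|G|}{\delta_n}\ge8\pi^2b_G\frac{\delta_n^2}{|G|^2}+\frac{|G|}{\delta_n}\ge c_0b_G^{1/3}.
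\end{equation}
Let $\Phi$ be the lower limit of $\int f\,(\delta_n^2(w_n'')^2+\delta_n^{-1}\chi_{\Delta_n})$ on the line. Suppose that $\Phi<\infty$, and pass to a subsequence realizing it. Label the components so that their masses $b_j^n$ decrease in $j$. By \eqref{eq:euler} we have $b^n_j\le Cj^{-3}$, and the lengths of the components tend to zero. After a diagonal extraction, $b_j^n\to b_j$ and the $j$-th component shrinks to a point $x_j$. It follows that
$$(u\cdot\xi)'=\chi_\omega-\sum_jb_j\boldsymbol\delta_{x_j},\qquad\Phi\ge c_0\sum_jf(x_j)b_j^{1/3}\ge c_0\sum_xf(x)\,|[u\cdot\xi](x)|^{1/3}.$$

{\bf Step 3. Integration.} By Fatou's lemma, $\Phi$ is finite on almost every line. Thus $u\in SBD(\R^2)$ and $e(u)=\chi_\omega I$. The inequality $[u]\odot\nu_u\le0$ forces $[u]=-b\nu_u$ with $b>0$. Integrating over the lines, and recalling that $f$ is arbitrary, we get
$$\mathfrak m\ge c_0b^{1/3}|\nu_u\cdot\xi|^{4/3}\HH^1\res J_u.$$
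We conclude by taking the supremum over a countable dense set of directions $\xi$.
\end{proof}

\section{Approximation by networks}\label{sec:5}

\subsection{Discretization of cable measures}

The following result is the core of the paper.

\begin{proposition}\label{prop:approx}
Let $\Sigma=b\,\tau\otimes\tau\,\HH^1\res J$ be a cable measure supported in a compact convex set $D$, with $b$ bounded and $\WW(\Sigma)<\infty$. Assume that $\dv\dv\Sigma=m_1-m_0$, where $m_0$ and $m_1$ are finitely supported positive measures on $D$. Then there are finite sums of wedges $\Sigma_j$, supported in $D$, such that
$$\dv\dv\Sigma_j=m_1-m_0,\qquad\Sigma_j\weakcs\Sigma,\qquad\limsup_{j\to\infty}\WW(\Sigma_j)\le\WW(\Sigma).$$
\end{proposition}

We use a martingale with covariance $\Sigma$, stopped on a grid of size $r$ at a rate proportional to the local weight. This rate makes the flux through each crossing point proportional to the weight there, however small it is. Near the main part of $J$ we stop at a much higher rate, which prevents a heavy cable from splitting into several lighter ones. The proof uses only the maximum principle.

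\begin{proof}
{\bf Step 1. The grid.} Rotate the axes so that $\tau_1\tau_2\ne0$ a.e.\ on $\{b>0\}$. Fix $\eta>0$ and $M\ge1$. By rectifiability, there is a finite union $\Gamma$ of disjoint compact $C^1$ arcs, nowhere tangent to the axes, such that $\int_{J\setminus\Gamma}b^{1/3}\dd\HH^1\le\eta$. We set $b=0$ off $J$.

Below, $r>0$ is small, and $o(1)$ refers to $r\to0$ with $\Gamma$ and $M$ fixed. The constants $c$, $C$ are independent of $\eta$, $\Gamma$, $M$ and $r$, while $C_\Gamma$ and $\alpha$ may depend on $\Gamma$. Let $0\le\chi_r\le1$ be smooth, equal to $1$ within distance $\sqrt r$ of $\Gamma$ and to $0$ beyond distance $2\sqrt r$. Put $a:=1+M\chi_r$.

To a line $\ell=\{x_i=t\}$ we associate the measure $\nu_\ell=\sum_{x\in J\cap\ell}\nu_x\boldsymbol\delta_x$, where $\nu_x=b(x)|\tau_i(x)|$. The coarea formula gives, for Borel sets $G$,
$$\Sigma_{ii}=\int\nu_{\{x_i=t\}}\dd t,\qquad\int\sum_{x\in J\cap G,\ x_i=t}\nu_x^{1/3}\dd t\le\int_{J\cap G}b^{1/3}\dd\HH^1.$$
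For $i=1,2$ and $j\in\mathbb Z$ we choose a grid line $\{x_i=t_{ij}\}$, with $t_{ij}\in[jr,jr+r/2]$, such that:
\begin{enumerate}[(G1)]
\item each $t_{ij}$ is a Lebesgue point of $t\mapsto\nu_{\{x_i=t\}}$ for the weak* topology, the lines miss the atoms of $m_0$ and $m_1$, and $b=0$ at the vertices of the grid;
\item summing over points of the grid, $r\sum_{x\notin\Gamma}\nu_x^{1/3}\le C\eta$ and $r\sum_{x\notin\Gamma,\,\chi_r(x)>0}\nu_x^{1/3}=o(1)$;
\item each point of $\Gamma$ on the grid lies on only one grid line, and is at distance at least $\alpha r$ from all the others.
\end{enumerate}
Condition (G1) excludes a null set of values $t_{ij}$. By Chebyshev's inequality, (G2) holds outside one third of each interval $[jr,jr+r/2]$. Here we use that $\int_{(J\setminus\Gamma)\cap\{\chi_r>0\}}b^{1/3}\to0$, because $\Gamma$ is closed. To obtain (G3), choose the vertical lines first. Then exclude the heights lying within $\alpha r$ of the height of a point of $\Gamma$ which is $\alpha r$-close to a vertical line. The slopes of $\Gamma$ are bounded above and below, so this removes a fraction at most $C_\Gamma\alpha$ of each interval. We fix $\alpha$ small.

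The points of $\Gamma$ on the grid are called \emph{main nodes}. There are at most $C_\Gamma/r$ of them. Define the atomic measure
$$\kappa=\sum_x\kappa_x\boldsymbol\delta_x:=\frac ar\sum_{\ell\text{ grid line}}\nu_\ell.$$
Since $b$ is bounded, $\kappa_x\le CM/r$ and $\kappa(D)\le C_\Gamma M/r^2$. Moreover, by (G2),
\begin{equation}\label{eq:small}
r^{4/3}\sum_{x\notin\Gamma}\kappa_x^{1/3}\le C\eta+o(1),\qquad r^2\kappa(\{\chi_r>0\}\setminus\Gamma)=o(1).
\end{equation}

{\bf Step 2. A martingale coupling.} Let $B$ be an open disc containing $D$. Let $\chi\in C_c^\infty(B;[0,1])$ be equal to $1$ near $D$. A superscript $\eps$ denotes mollification at scale $\eps\ll r$, and $\theta_\eps$ is an even one-dimensional mollifier. Set $\Theta_i(t)=\sum_j\theta_\eps(t-t_{ij})$ and
$$A:=\Sigma^\eps+\eps I,\qquad K_0:=\frac ar\sum_{i=1}^2\Theta_i(x_i)A_{ii},\qquad K:=K_0+m_1^\eps.$$
By (G1), $K_0\LL^2\res B\weakcs\kappa$ as $\eps\to0$. For $h\in C^\infty(\overline B)$, let $Ph$ be the solution $\psi$ of
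$$-A:\nabla^2\psi+K\psi=Kh\ \text{ in }B,\qquad\psi=h\ \text{ on }\partial B.$$
The coefficients are smooth, $A$ is uniformly elliptic, and $K\ge0$. By the maximum principle $P$ is a positive operator, and it fixes affine functions. Hence $Ph(x)=\int h\dd P_x$, where $P_x$ is a probability measure with barycenter $x$. Since $\dv\dv(\chi A)=m_1^\eps-m_0^\eps+\eps\Delta\chi$, multiplying the equation by $\chi$ gives
$$\int\chi\,(K_0+m_0^\eps)\,Ph\dd x=\int\chi Kh\dd x+O(\eps\|h\|_\infty).$$
Let $\pi$ be a weak* limit point, as $\eps\to0$, of the measures $\chi(K_0+m_0^\eps)(x)\dd x\,P_x(\mathrm dy)$. Its marginals are
$$\mathsf s:=\kappa+m_0,\qquad\mathsf t:=\kappa+m_1.$$
They are atomic and carried by a countable set $X\subset D$. Therefore $\pi=\sum\lambda_{xy}\boldsymbol\delta_{(x,y)}$, with $\lambda_{xy}\ge0$ and
\begin{equation}\label{eq:mart}
\sum_y\lambda_{xy}=\mathsf s_x,\qquad\sum_x\lambda_{xy}=\mathsf t_y,\qquad\sum_y\lambda_{xy}(y-x)=0.
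\end{equation}

{\bf Step 3. Three estimates.} We claim first that the steps have length of order $r$:
\begin{equation}\label{eq:tail}
\sum_y\lambda_{xy}e^{c|y-x|/r}\le C\,\mathsf s_x.
\end{equation}
Let $N(t)=\int_0^t\Theta_i-t/r$, so that $|N|\le2$. Consider $h=e^{\varphi(x_i)}$ with $\varphi'=(N\pm4)/(36r)$. Then $1/(18r)\le\pm\varphi'\le1/(6r)$, and
$$\varphi''+(\varphi')^2\le\frac{\Theta_i}{36r}.$$
Hence $A:\nabla^2h\le\frac12Kh$, and $Ph\le2h$ by comparison. Using both signs and $i=1,2$, we get $\int e^{c|y-x|/r}\dd P_x(y)\le C$. This implies \eqref{eq:tail}.

Next, let $G$ be a symmetric matrix and let $g\in C_c^\infty(B)$ be supported in $\{\chi=1\}$. We claim that
\begin{equation}\label{eq:cov}
\frac12\sum_{x,y}\lambda_{xy}\,g(x)\,G(y-x)\cdot(y-x)=\langle\Sigma,gG\rangle+O(r),
\end{equation}
with a constant independent of $M$. Put $q(x)=\frac12Gx\cdot x$ and
$$\psi(x):=Pq(x)-q(x)=\frac12\int G(y-x)\cdot(y-x)\dd P_x(y).$$
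Then $|\psi|\le Cr^2$ and $-A:\nabla^2\psi+K\psi=A:G$. For $f\in C_c^\infty(B)$ we have $\int A:\nabla^2f=\int f(m_1^\eps-m_0^\eps)$. Take $f=\chi^2\psi^2$, and use $\psi\,A:\nabla^2\psi\ge-|\psi||A:G|$ together with the Cauchy--Schwarz inequality. This gives $\int\chi^2A\nabla\psi\cdot\nabla\psi\le Cr^2$. The choice $f=g\psi$ then gives $\int gA:\nabla^2\psi=O(r)$. Thus $\int gK\psi=\int gA:G+O(r)$. Replacing $K$ by $K_0+m_0^\eps$ changes the left side by $O(r^2)$, and \eqref{eq:cov} follows. In particular,
\begin{equation}\label{eq:second}
\sum_{x,y}\lambda_{xy}|y-x|^2\le C.
\end{equation}

Finally, let $\ell$ be a grid line and let $x\notin\ell$. We claim that
\begin{equation}\label{eq:over}
\sum_{y\,:\ \ell\text{ separates }x\text{ from }y}\lambda_{xy}\dist(y,\ell)\le r\sum_{y\in\ell}\frac{\lambda_{xy}}{a(y)}.
\end{equation}
Say $\ell=\{x_1=t\}$, and let $h$ be the mollification of $(x_1-t)_+$ by $\theta_\eps$. The function $Ph-h$ vanishes on $\partial B$ and satisfies
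$$(-A:\nabla^2+K)(Ph-h)=A_{11}\theta_\eps(x_1-t)\le K\,\frac{rg_\ell}{a}$$
for small $\eps$, where $g_\ell$ is any cutoff function equal to $1$ near $\ell$. Thus $Ph-h\le P(rg_\ell/a)$. Let $\eps\to0$, let $g_\ell$ decrease to the indicator function of $\ell$, and use the last identity in \eqref{eq:mart}. This proves \eqref{eq:over}.

{\bf Step 4. A finite network.} Let $X_n$ be finite sets increasing to $X$, which contain the main nodes in $X$ and the atoms of $m_0$ and $m_1$. For $z\in X\setminus X_n$ we have $\mathsf s_z=\mathsf t_z=\kappa_z$, and we put $p_{zy}=\lambda_{zy}/\kappa_z$. We observe the chain only on $X_n$: for $x,y\in X_n$, set
$$\lambda^n_{xy}:=\lambda_{xy}+\sum_{j\ge1}\ \sum_{z_1,\dots,z_j\notin X_n}\lambda_{xz_1}p_{z_1z_2}\cdots p_{z_jy}.$$
Let $o_j(z)$ be the total weight of the paths which start in $X_n$ and then make $j$ steps outside $X_n$, the last one ending at $z$. By induction on the number of terms and \eqref{eq:mart}, we have $\sum_jo_j(z)\le\kappa_z$. Hence the total mass of $o_j$ tends to zero. Since $D$ is bounded, the first and third identities in \eqref{eq:mart} follow for $\lambda^n$. The same bound gives $\sum_x\lambda^n_{xy}\le\mathsf t_y$. Equality holds because $m_0(D)=m_1(D)$, so that $\mathsf s(X_n)=\mathsf t(X_n)$. Therefore $\lambda^n$ satisfies \eqref{eq:mart} on $X_n$. Extending it by zero, we have $\sum|\lambda^n_{xy}-\lambda_{xy}|\to0$.

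We now sort the targets into finitely many \emph{bins} $Z$. Each main node is a bin, and so is each atom of $m_1$. The other bins are the edges of the grid squares meeting $D$, with the main nodes removed. Put
$$\lambda_{xZ}^n=\sum_{y\in Z}\lambda_{xy}^n,\qquad d_{xZ}=\dist(x,Z)+2r,$$
and define $\lambda_{xZ}$ likewise. When $\lambda^n_{xZ}>0$, let $\bar y=\bar y(x,Z)$ be the barycenter of $(\lambda^n_{xy})_{y\in Z}$. Define
\begin{equation}\label{eq:hat}
\Sigma^r:=\sum_{x,Z}\lambda^n_{xZ}V_{x\bar y}+\sum_{x,Z}\sum_{y\in Z}\lambda^n_{xy}V_{\bar yy}.
\end{equation}
This is a finite sum of wedges in $D$. By \eqref{eq:wedge} and \eqref{eq:mart},
$$\dv\dv\Sigma^r=\mathsf t-\mathsf s=m_1-m_0.$$
Testing with $|x|^2/2$ shows that $\tr\Sigma^r$ has the same mass as $\tr\Sigma$.

There are finitely many bins, $\lambda^n_{xZ}\le\mathsf s_x$, and $\sum_x\mathsf s_x^{1/3}<\infty$. By dominated convergence, we can choose $n=n(r)$ such that
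\begin{equation}\label{eq:n}
\sum_{x,y}|\lambda^n_{xy}-\lambda_{xy}|+\sum_{x,Z}|\lambda_{xZ}^n-\lambda_{xZ}|^{1/3}\le r.
\end{equation}
The terms of \eqref{eq:hat} indexed by $(x,Z)$ have total integral $\frac12\sum_{y\in Z}\lambda^n_{xy}(y-x)\otimes(y-x)$, and they are supported within distance $d_{xZ}$ of $x$. By \eqref{eq:tail}, we have $\sum\lambda_{xZ}d_{xZ}^3\le C_\Gamma Mr$. Hence \eqref{eq:cov} and \eqref{eq:n} imply that $\Sigma^r\weakcs\Sigma$ as $r\to0$.

{\bf Step 5. The cost.} We split \eqref{eq:hat} into four parts. By \eqref{eq:n}, we may replace $\lambda^n_{xZ}$ by $\lambda_{xZ}$ in the bounds for (b) and (c). For small $r$ and $T\ge1$, at most $CT^2$ bins lie within distance $Tr$ of a given point.

(a) \emph{The second sum in \eqref{eq:hat}.} Only bins contained in edges contribute. The part carried by the edge containing $Z$ has weight at most $2r\kappa(Z)$, hence cost at most $Cr^{4/3}\kappa(Z)^{1/3}$. By \eqref{eq:small}, the total cost is at most $C\eta+o(1)$.

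(b) \emph{Wedges whose source $x$ is not a main node.} By \eqref{eq:tail}, $\lambda_{xZ}\le C\mathsf s_xe^{-cd_{xZ}/r}$. Therefore
$$\sum_Z\lambda_{xZ}^{1/3}d_{xZ}^{4/3}\le C\mathsf s_x^{1/3}r^{4/3}.$$
By \eqref{eq:small}, the total cost is again at most $C\eta+o(1)$.

(c) \emph{Wedges from a main node $x$ to a bin other than $x$ and its two neighbors along the same arc.} Let $\Phi$ be the sum of the corresponding $\lambda_{xZ}$. The transitions with $|y-x|>\sqrt r$ contribute $o(1)$, by \eqref{eq:tail}. Among the others, those ending at a point which is not a main node contribute $o(r^{-2})$, by \eqref{eq:mart} and \eqref{eq:small}.

In the remaining transitions, $y$ is a main node of the same arc, and a third main node lies between $x$ and $y$. The grid line through that node separates $x$ from $y$, and its distance from $y$ is at least $\alpha r$ by (G3). Sum \eqref{eq:over} over all main nodes $x$ and all lines $\ell\not\ni x$. The points $y$ on the right side satisfy $|y-x|\ge\alpha r$, and $a(y)>M$ whenever $|y-x|\le\sqrt r$. By \eqref{eq:second}, these transitions contribute at most $C/(M\alpha^3r^2)+o(1)$. Altogether,
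$$r^2\Phi\le C_\Gamma/M+o(1).$$
There are at most $C_\Gamma T^2/r$ pairs $(x,Z)$ of this kind with $d_{xZ}\le Tr$. Use H\"older's inequality for these pairs and \eqref{eq:tail} for the others. The cost is then at most
$$C_\Gamma T^{8/3}(r^2\Phi)^{1/3}+C_\Gamma M^{1/3}e^{-cT}.$$
With $T=M^{1/10}$, this is at most $C_\Gamma M^{-1/15}+o(1)$.

(d) \emph{Wedges between neighboring main nodes.} They are carried by polygonal lines inscribed in $\Gamma$. Divide $\Gamma$ into finitely many closed subarcs $\Gamma_i$, and divide the polygonal lines accordingly. Apply H\"older's inequality on each piece, and use $\Sigma^r\weakcs\Sigma$. The upper limit of the cost is at most
$$\sum_i\HH^1(\Gamma_i)^{2/3}\Big(\int_{\Gamma_i}b\dd\HH^1\Big)^{1/3}.$$
As the subdivision is refined, this tends to $\int_\Gamma b^{1/3}\dd\HH^1\le\WW(\Sigma)$.

We have proved that
$$\limsup_{r\to0}\WW(\Sigma^r)\le\WW(\Sigma)+C\eta+C_\Gamma M^{-1/15}.$$
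Let $M\to\infty$, then $\eta\to0$, and take a diagonal sequence.
\end{proof}

\subsection{Networks near the boundary}

At the clamped boundary we use a network which refines in a controlled way. The choice of weights below is in the spirit of \cite{CDEFT}.

\begin{lemma}\label{lem:lag}
Let $O\subset\R^2$ be bounded and open, and let $\hh=\dist(\cdot,\partial O)/100$. There is a function $\varphi$ on $O$, locally the maximum of finitely many affine functions, with the following properties, where $C$ and $\alpha>0$ are universal. Call \emph{cells} the sets on which $\varphi$ coincides with one of these functions.
\begin{enumerate}[i)]
\item We have $|\nabla\varphi(x)-x|\le C\hh(x)$, and the cell containing $x$ has diameter at most $C\hh(x)$.
\item If $\rho\le\alpha\hh(x)$ and $B_\rho(x)$ meets more than two cells, then it meets exactly three. They have a common vertex in $B_{C\rho}(x)$, and their gradients span a triangle of area at least $\alpha\hh(x)^2$.
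\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{p_i\}_{i\in\mathbb N}$ be a maximal subset of $O$ such that $|p_i-p_j|\ge\max(h_i,h_j)$ for $i\ne j$, where $h_i=\hh(p_i)$. Set
$$\ell_i(x)=\tfrac12|x|^2-\tfrac12|x-p_i|^2+a_i,\qquad0\le a_i\le\vartheta h_i^2,\qquad\varphi=\sup_i\ell_i.$$
Let $0<\eta\le\vartheta\le1/100$. Call $i$ \emph{active} at $x$ if $\ell_i(x)\ge\varphi(x)-\eta\hh(x)^2$. By maximality, some $p_i$ lies within $1.1\,\hh(x)$ of $x$. So all active points lie within $2\hh(x)$ of $x$, which proves i).

Active points are at mutual distance at least $0.9\,\hh(x)$, and their squared distances to $x$ differ by $O(\vartheta\hh(x)^2)$. Three distinct points of a circle are not collinear. By compactness we can thus fix $\vartheta$ so that any three active points span a triangle of area at least $c\hh(x)^2$.

Suppose that four indices are active at $x$, and let $i$ be the largest. Write $p_i$ as an affine combination of the other three points. The coefficients are bounded. Subtracting from $\ell_i$ the same combination of the other three functions, we obtain a constant $a_i-a'$, where $a'$ does not depend on $a_i$. Evaluating at $x$ gives $|a_i-a'|\le C\eta h_i^2$. For each $i$, only boundedly many triples can occur. If $\eta$ is small, we can therefore choose $a_1,a_2,\dots$ successively so that four indices are never active at the same point.

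If $B_\rho(x)$ meets the cell of $\ell_i$, then $\varphi(x)-\ell_i(x)\le C\rho\hh(x)$. For small $\alpha$, the ball thus meets at most three cells. If it meets three, the corresponding functions coincide at a point of $B_{C\rho}(x)$. All three are active at that point, so no other function is, and the point is their common vertex.
\end{proof}

By ii), all vertices are trivalent and the edges have length comparable to $\hh$. Also, two edges come close to each other only near a common vertex. The field $u_O:=(x-\nabla\varphi)\chi_O$ has normal compressive jumps of size comparable to $\hh$. It has no singular part on $\partial O$, because $|u_O|\le C\hh$. Summing over the edges gives
\begin{equation}\label{eq:lagcost}
\int_{J_{u_O}}|[u_O]|^{1/3}\dd\HH^1\le C\int_O\hh^{-2/3}\dd x.
\end{equation}
In particular $u_\omega\in\UU$, so that $\UU$ is not empty.

We call $u\in\UU$ a \emph{network} if two conditions hold. First, $\Sigma_u$ is locally in $\omega$ a finite sum of wedges. Second, $u=u_O$ near $\partial\omega$, for an open set $O\subset\omega$ which contains all points of $\omega$ near $\partial\omega$.

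\begin{proposition}\label{prop:dense}
For every $u\in\UU$ there are networks $u_j\to u$ in $L^1$ such that $\limsup_jF_0(u_j)\le F_0(u)$.
\end{proposition}

\begin{proof}
Assume that $0\in\omega$. For $\theta<1$ close to $1$, let
$$O=\omega\setminus\theta\overline\omega,\qquad u'(x)=\theta u(x/\theta)+u_O(x).$$
Then $u'\in\UU$, and $u'\to u$ in $L^1$ as $\theta\to1$. Since $|\{x\in O:\hh(x)<s\}|\le C\min(s,1-\theta)$, the right side of \eqref{eq:lagcost} is at most $C(1-\theta)^{1/3}$.

An edge $[z,z']$ of $u_O$ with weight $b$ carries the measure $\lambda_{zz'}(V_{zz'}+V_{z'z})$, where $\lambda_{zz'}=b/|z-z'|$. At each vertex $z$ we have $\sum_{z'}\lambda_{zz'}(z'-z)=0$. Let $Y$ be the set of vertices at distance less than $\frac14\dist(\theta\omega,\partial\omega)$ from $\partial\omega$, and put
$$\Sigma_{\rm out}=\sum_{z\in Y}\sum_{z'}\lambda_{zz'}V_{zz'},\qquad\Sigma_{\rm in}=\Sigma_{u'}-\Sigma_{\rm out}.$$
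Then $\Sigma_{\rm in}$ is a cable measure with bounded weight, supported in a compact convex set $D\subset\omega$. By \eqref{eq:wedge},
$$\dv\dv\Sigma_{\rm in}=\sum_{z\in Y,\,z'\notin Y}\lambda_{zz'}(\boldsymbol\delta_z-\boldsymbol\delta_{z'}),$$
and this sum is finite.

Let $\Sigma_j$ approximate $\Sigma_{\rm in}$ as in Proposition \ref{prop:approx}. Then $\Sigma_j-\Sigma_{\rm in}=\cof Ez_j$ with $z_j$ supported in $D$, and $z_j\to0$ in $L^1$. The field $u_j=u'-z_j$ is a network, with $\Sigma_{u_j}=\Sigma_{\rm out}+\Sigma_j$. Moreover,
$$\limsup_j\WW(\Sigma_{u_j})\le\WW(\Sigma_{\rm out})+\WW(\Sigma_{\rm in})\le\WW(\Sigma_u)+C(1-\theta)^{1/3}.$$
The foundation term converges because $\UU$ is bounded in $L^\infty$. A diagonal argument completes the proof.
\end{proof}

\section{Buckling along a network}\label{sec:6}

\noindent In this section $(x,y)$ usually denotes orthonormal coordinates along and across a straight line, and subscripts $x,y$ denote derivatives. We use two invariances. The strain $S(u,w)$ is unchanged by the \emph{tilt}
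$$(u,w)\mapsto\big(u-(w+\tfrac12p\cdot X)p,\ w+p\cdot X+\text{const}\big),\qquad p\in\R^2,$$
where $X$ is the position vector. Also, for a matrix $Q$ and $t>0$, the pair $(Q^Tu(QX/t),\,t^{1/2}w(QX/t))$ has strain $t^{-1}Q^TS(u,w)Q$.

\subsection{Tubes}

Let $w(x,y)$ be smooth and vanish for large $|y|$. There is a unique field $u^w=(u_1,u_2)$ which vanishes below the support of $w$ and satisfies $S_{12}=S_{22}=0$, namely
$$u_2=-\frac12\int_{-\infty}^yw_y^2,\qquad u_1=-\int_{-\infty}^y(\partial_xu_2+w_xw_y).$$
Write $S^w:=\partial_xu_1+\frac12w_x^2$ for the remaining component of the strain. The following facts are checked by differentiation.
\begin{enumerate}[(T1)]
\item Let $w$ be even in $y$, and put $b(x)=\frac12\int w_y^2\dd y$. Then $u^w=(b'y,-b)$ above the support of $w$. If $b$ is affine and $w=Hp(x/l,y/d)$ for a smooth $p$, then $S^w$ is supported in a strip $|y|\le Cd$ and $|S^w|\le CH^2/l^2$. Here $C$ depends only on the support of $p$ and on its derivatives.
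\item For $\zeta=\zeta(x)$,
$$S^{\zeta w}=\zeta^2S^w+(\zeta^2)'\Big(2u_1+\int_{-\infty}^yw_xw_y\Big)-(\zeta^2)''\Big(\frac{w^2}4+\int_{-\infty}^yu_2\Big)+\frac12(\zeta')^2w^2.$$
\item If $\hat w(x,y)=w(x,y-c(x))$, then $u^{\hat w}=(u_1-c'u_2,u_2)$ and $S^{\hat w}=S^w-c''u_2$, the right sides being evaluated at $(x,y-c(x))$.
\end{enumerate}

\subsection{Junctions}

Let $q_1,\dots,q_m$ be the vertices of a convex polygon, and let $\psi(X)=\max_iq_i\cdot X$. The gradient of $\psi$ jumps across $m$ rays. On each ray we use coordinates $(x,y)$ in which the ray is $\{x>0,\,y=0\}$. Then $\nabla\psi=q^\pm$ for $\pm y>0$, with $q^+-q^-=(0,b)$ and $b>0$.

\begin{lemma}\label{lem:junction}
There are constants $R_0,R,C$ and, for each $L\ge R$, a smooth pair $(U,W)$ on $\R^2$ with the following properties.
\begin{enumerate}[i)]
\item We have $W\ge0$ and $|U|+|W|+|\nabla W|\le C$. At distance at least $R_0$ from the rays, $(U,W)=(-\nabla\psi,0)$.
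\item Along each ray, for $x\ge R$ and $|y|\le2R_0$, the function $W$ is even about a line $y=c_*$, $\frac12\int W_y^2\dd y=b$, $U=-q^-+u^W$, and $|W_x|+|u_1^W|\le C/x$. For $x\ge L$, the function $W$ is a profile independent of $x$ and $L$. The number $c_*$ is independent of $L$.
\item We have $\int_{\R^2}|S(U,W)|^2\le CL^{-3}$ and $\int_{B_{2L}}|\nabla^2W|^2\le CL$.
\end{enumerate}
For triangles $c_*=0$. On compact families of nondegenerate triangles, the constants and the derivatives of the profiles are uniformly bounded.
\end{lemma}

\begin{proof}
{\bf Step 1. A piecewise affine triple junction.} Take first
$$q_{1,2}=\big(\tfrac1{2\sqrt3},\pm\tfrac12\big),\qquad q_3=\big(-\tfrac1{\sqrt3},0\big).$$
In the sector between the polar angles $0$ and $\pi/3$, consider the points
$$P_0=(0,0),\qquad P_1=\Big(\frac1{\sqrt3},1\Big),\qquad P_2=\Big(\frac{7-4\sqrt3}{\sqrt3},0\Big).$$
Outside the triangle $P_0P_1P_2$, set
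$$U_0=\Big(-\frac1{2\sqrt3},-\frac{\min(y,1)}2\Big),\qquad W_0=(1-y)_+ ,$$
so that the strain vanishes there. Extend the pair affinely to the triangle, with $U_0(P_0)=0$ and $W_0(P_0)=2/\sqrt3$. The strain vanishes on the triangle as well, provided that
$$(U_0(P)-U_0(P'))\cdot(P-P')+\tfrac12\big(W_0(P)-W_0(P')\big)^2=0$$
on each side $PP'$. On $P_1P_2$ this holds by continuity. On $P_0P_1$ it reads $-\frac23+\frac23=0$. On $P_0P_2$ it reads $-\frac{7-4\sqrt3}6+\frac12(\frac2{\sqrt3}-1)^2=0$.

The field $U_0$ is tangent to both sides of the sector. Reflections therefore extend $(U_0,W_0)$ to a continuous piecewise affine pair on $\R^2$, with zero strain and $W_0\ge0$.

{\bf Step 2. General polygons.} Choose constants $a_i$ such that the affine functions $\ell_i=q_i\cdot X+a_i$ define a trivalent diagram, which holds for generic $a_i$. Fix a small $t>0$. At each vertex of the diagram, transplant the pair of Step 1 by the second invariance with parameter $t$. Here $Q^T$ maps the reference triangle to the relevant triangle of gradients, up to a translation which is subtracted from $U_0$. Along the edge between the cells $i$ and $j$, away from the vertex, the result is
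$$W_0=\sqrt t\,\Big(1-\frac{|\ell_i-\ell_j|}t\Big),\qquad U_0=-\frac{q_i+q_j}2-\frac{\ell_i-\ell_j}{2t}(q_i-q_j)$$
in the strip $|\ell_i-\ell_j|\le t$. These formulas do not depend on the vertex, so the pieces fit together.

We obtain a pair with zero strain, $W_0\ge0$, and finitely many folds. The unbounded folds come in symmetric groups of three, parallel to the rays. For a triangle we take $a_i=0$ and $t=1$, and the construction depends continuously on the triangle.

{\bf Step 3. Smoothing the folds.} Fix a smooth even function $\Pi$ with
$$\Pi(t)\ge|t|,\qquad\Pi(t)=|t|\ \text{ for }|t|\ge1,\qquad\int_0^1(\Pi')^2=1.$$
It is obtained by rounding $|t|$ convexly and adding a suitable multiple of an even bump. Near a fold, after a tilt and the subtraction of a rigid motion, we have $W_0=\mu|y|$ and $U_0=(0,-\mu^2y/2)$ for some $\mu\in\R$.

Let $d(x)$ be a smooth function comparable to the distance from the endpoints of the fold, with $|d'|+d|d''|\le C$. On unbounded folds we let $d$ be the coordinate along the ray, once that coordinate exceeds $R$. Let $g$ be smooth and nondecreasing on $(0,\infty)$, with $g(t)=t^{2/3}$ for $t\le\frac12$ and $g(t)=1$ for $t\ge1$. For a small constant $\kappa_0$, put $s=\kappa_0g(d/L)$ and
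$$W=\mu s\,\Pi(y/s),\qquad U_2=-\frac12\int_0^yW_y^2,\qquad U_1=-\int_{-\infty}^y(\partial_xU_2+W_xW_y).$$
The last integrand is odd and vanishes for $|y|\ge s$. Hence $(U,W)=(U_0,W_0)$ for $|y|\ge s$. In the lens $|y|<s$ we have $S_{12}=S_{22}=0$ and, as long as $s\le d$,
$$|S_{11}|\le C\frac{s^2}{d^2},\qquad|U_1|\le C\frac{s^2}d,\qquad|W_x|\le C\frac sd,\qquad|\nabla^2W|\le\frac Cs.$$
Moreover $S=0$ where $d\ge L$. We then undo the tilt.

Let $\rho=L^{-2}$. Outside the discs of radius $\rho$ about the vertices of the fold pattern, we have $s\le C\kappa_0\min(1,d)$. For small $\kappa_0$ the lenses are therefore disjoint there. The sign of $W$ is also preserved. If the fold lies in $\{W_0=0\}$, then $\mu\ge0$ and $W\ge W_0$. On every other fold $W_0\ge c\min(1,d)$, while $|W-W_0|\le Cs$.

Each fold contributes at most
$$C\int\frac{s^5}{d^4}\dd x\le CL^{-10/3}\int_0^Ld^{-2/3}\dd d\le CL^{-3}\qquad\text{and}\qquad C\int\frac{\dd x}s\le CL$$
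to the two integrals in iii). In the disc of radius $2\rho$ about a vertex, we use a cutoff to interpolate between $(U,W)$ and the value of $(U_0,W_0)$ at the vertex. This keeps $W\ge0$ and $|\nabla U|+|\nabla W|\le C$, and adds $C\rho^2$ and $C$ to the two integrals.

Along a ray, the three folds are parallel and are smoothed symmetrically, and $S_{12}=S_{22}=0$. This gives ii).
\end{proof}

The lemma holds trivially for $m=2$, with a straight tube of fixed even profile, and for $m=1$, with $W=0$.

\subsection{The recovery sequence}

\begin{proposition}\label{prop:upper}
Assume \eqref{eq:regime}, and let $u$ be a network. Then there are admissible triples with $u_n\to u$ in $L^1$ and $\limsup_nF_n(u_n,w_n,\Delta_n)\le F_0(u)$.
\end{proposition}

\begin{proof}
We drop the index $n$. Recall that $\sigma=\delta/\sqrt\Lambda$, so that $\Lambda\sigma\to0$. The set $J_u$ is a locally finite graph with straight edges. On each edge the weight $b$ is affine, and it is positive except possibly at one endpoint. The field $v=x-u$ is a rigid motion on each face. If $v^\pm$ are the rigid motions on the two sides of an edge, then $v^+-v^-=(-b'y,b)$.

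At a vertex $z$, the vectors $b(z)\nu$ of the incident edges add up to zero. The limits of $v$ at $z$ are therefore the vertices of a convex polygon, possibly reduced to one or two points. Its rays are the edges with $b(z)>0$.

We construct $(\tilde u,w)$ with small strain, and then take $(x+\tilde u,w,\{w>0\})$. Fix a small $h_*>0$ such that $u=u_O$ and $\hh=\dist(\cdot,\partial\omega)/100$ within distance $2h_*$ of $\partial\omega$. Call a vertex \emph{fine} if its distance from $\partial\omega$ is less than $h_*$, and \emph{coarse} otherwise. There are finitely many coarse vertices.

{\bf Step 1. Fine vertices.} Let $z$ be fine, with $h=\hh(z)\ge\sigma$. Let $p_1,p_2,p_3$ be the values of $v$ near $z$, and let $\bar p$ be their mean. Put
$$d=c_1\min\{\delta h^{1/3},\ \sigma^{2/5}h^{3/5}\},\qquad L=c_2h/d,$$
where $0<c_1\ll c_2\ll1$ are universal. Apply Lemma \ref{lem:junction} to the triangle with vertices $(p_i-\bar p)/h$. On $B_{2Ld}(z)$, set
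$$\tilde u=-\bar p+hU\Big(\frac{\cdot-z}d\Big),\qquad w=(hd)^{1/2}W\Big(\frac{\cdot-z}d\Big).$$

On an edge joining two fine vertices, the two end profiles are even and nonnegative, and have comparable widths and heights. Both satisfy $\frac12\int w_y^2=b$. In the middle third of the edge we pass smoothly from one to the other through convex combinations, normalized so that $\frac12\int w_y^2=b$. We set $\tilde u=-v^-+u^w$ near the edge, and $(\tilde u,w)=(-v,0)$ away from the junctions and tubes. By Lemma \ref{lem:lag} and (T1), these definitions agree wherever they overlap.

By Lemma \ref{lem:junction} iii) and (T1), the membrane, bending and delamination energies of the junction at $z$ and of these edges add up to at most
$$C\Big(\Lambda\frac{d^3}h+\delta^2\frac{h^2}{d^2}+\frac{hd}\delta\Big)\le C\big(h^{4/3}+\Lambda\sigma^{6/5}h^{4/5}\big).$$
Here we used $d^5\le\sigma^2h^3$ and $\delta^2=\Lambda\sigma^2$. There are at most $C/h$ vertices with $\hh\in[h,2h]$. Summing over dyadic $h\in[\sigma,h_*]$ gives a total of at most $C(h_*^{1/3}+\Lambda\sigma)$.

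{\bf Step 2. The boundary condition.} Let $\zeta$ be a cutoff function which vanishes where $\dist(\cdot,\partial\omega)\le200\sigma$ and equals $1$ where $\dist(\cdot,\partial\omega)\ge400\sigma$, with $|\nabla^j\zeta|\le C\sigma^{-j}$. We replace $(u',w)$, where $u'=x+\tilde u$, by $(\zeta^2u',\zeta w)$. Then
$$S(\zeta^2u',\zeta w)=\zeta^2S(u',w)+2\zeta\nabla\zeta\odot u'+\zeta w\nabla\zeta\odot\nabla w+\tfrac12w^2\nabla\zeta\otimes\nabla\zeta.$$
In the transition layer, $|u'|+|w||\nabla w|\le C\sigma$ and $|w|\le C\sigma$, so the last three terms are bounded. There, $|\nabla w|^2\le Ch/d$ on a fraction $Cd/h$ of the area, and $\nabla w=0$ elsewhere. The additional membrane and bending energy is therefore at most $C\Lambda\sigma$.

{\bf Step 3. Coarse vertices.} Fix a small $\rho>0$. From now on $C$ may depend on $u$ and $h_*$, and the symbol $O(\cdot)$ may also depend on $\rho$. At a coarse vertex $z$, apply Lemma \ref{lem:junction} to the polygon of limits of $v$, with $L=\rho/\delta$. Consider
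\begin{equation}\label{eq:core}
\Big(U\Big(\frac{\cdot-z}\delta\Big),\ \delta^{1/2}W\Big(\frac{\cdot-z}\delta\Big)\Big).
\end{equation}
On $B_{2\rho}(z)$, the squared $L^2$ norm of its strain is $O(\delta^3)$. Its bending and delamination energies are at most $C\rho$. This pair ignores the variation of $b$ along the edges, which we now take into account.

Let $[0,l]\times\{0\}$ be an edge issuing from $z$, and let $R_1$ be a large constant. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,R_1]$ and to $1$ on $[2R_1,\infty)$. Put
$$\tilde b(x)=b(0)+\chi(x/\delta)^2\big(b(x)-b(0)\big).$$
If $b(0)>0$, let $w^0$ be the deflection of \eqref{eq:core} along this edge, recentered so as to be even in $y$. Set $\zeta=(\tilde b/b(0))^{1/2}$ and $c=\delta c_*\tilde b/b(0)$. If $b(0)=0$, let $w^0=\delta^{1/2}p(y/\delta)$, where $p\ge0$ is a fixed smooth even profile with compact support and $\frac12\int(p')^2=1$. Set $\zeta=\chi(x/\delta)\,b^{1/2}$ and $c=0$. In both cases, for $R_1\delta/4\le x\le2\rho$, define
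$$w(x,y)=\zeta(x)\,w^0(x,y-c(x)).$$
This agrees with \eqref{eq:core} for $x\le R_1\delta$. Note also that $c'\tilde b=\tilde b'c$.

By Lemma \ref{lem:junction}, we have
$$|w^0|\le C\delta^{1/2},\qquad|w^0_y|\le C\delta^{-1/2},\qquad|w^0_x|\le C\delta^{1/2}/x,\qquad|u_1^{w^0}|\le C\delta/x.$$
Furthermore $|(\zeta^2)'|\le C$, $(\zeta')^2\le C/x$ and $(\zeta'')^2\le C/x^3$. We also have $\delta|(\zeta^2)''|+|c''|\le C$, and these two terms vanish for $x\ge2R_1\delta$. By (T2) and (T3), in a strip $|y|\le C\delta$ the strain $S^w$ differs from the shifted $\zeta^2S^{w^0}$ by at most $C\delta/x$. Its squared $L^2$ norm is thus $O(\delta^2)$. The bending and delamination energies are at most $C\rho+o(1)$.

{\bf Step 4. Edges with a coarse endpoint.} At each end of such an edge, the deflection built so far has settled, up to the shift $c$, to the form $\delta^{1/2}p(x,y/\delta)$. Here $p$ is smooth, nonnegative, even in its second variable and independent of $\delta$, with $\frac12\int p_t^2\dd t=b(x)$. At a fine endpoint this holds because $d=c_1\delta h^{1/3}$ for large $n$, since $\Lambda\delta^3\to0$. There $b$ is constant and $c=0$.

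Equality holds in \eqref{eq:euler} for a profile of the form $1+\cos$ on one period. By mollification, there is an even nonnegative $p_*\in C_c^\infty(\R)$ with
$$\frac12\int(p_*')^2=1,\qquad\int(p_*'')^2+|\{p_*>0\}|\le c_0+\rho.$$
On the rest of the edge we take $p(x,t)=b^{2/3}p_*(b^{-1/3}t)$. We connect it to the end profiles through normalized convex combinations, on intervals so short that they contribute at most $\rho$ to $\int(\int p_{tt}^2\dd t+|\{p(x,\cdot)>0\}|)\dd x$. We extend $c$ smoothly to the whole edge, with $|c|+|c'|+|c''|=O(\delta)$ on this middle part, and set
$$w=\delta^{1/2}p\Big(x,\frac{y-c(x)}\delta\Big).$$
By (T1) and (T3), $S^w=O(\delta)$ on the middle part. Its bending and delamination energies add up to at most $c_0\int b^{1/3}\dd x+C\rho+o(1)$.

{\bf Step 5. Gluing the in-plane displacements.} The deflection $w$ is now defined everywhere. Near the coarse part of the network we have three kinds of in-plane fields:
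\begin{itemize}
\item the field \eqref{eq:core}, in the disc $B_{R_1\delta}(z)$;
\item the field $-v^-+u^w$ along each edge, at distance at least $R_1\delta/4$ from its coarse endpoints, in the region where $|y|$ is less than a small multiple of the distance to the endpoints;
\item the field $-v$, at distance at least $C\delta$ from the edges.
\end{itemize}
For large $R_1$, the regions attached to different edges are disjoint and contain their tubes.

By (T1) and (T3), above the tube we have $u^w=(\tilde b'y+c'\tilde b-\tilde b'c,\,-\tilde b)$, where $\tilde b=b$ away from the coarse endpoints. It follows that any two of the three fields differ by $O(\delta)$ where both are defined. They coincide, except in two zones. The first consists of the points within distance $C\delta$ of a coarse vertex, and the second lies along the middle parts of the edges, at a distance from the vertices independent of $\delta$. Outside the tubes, the strains of the three fields are bounded in the first zone, are $O(\delta)$ in the second, and vanish elsewhere.

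We glue the fields by a partition of unity, whose gradients are $O(1/\delta)$ in the first zone and $O(1)$ in the second. For fixed $w$, the strain is affine in the in-plane field. The gluing error is therefore $O(1)$ on an area $O(\delta^2)$, and $O(\delta)$ elsewhere. The total membrane energy of the coarse part is $O(\Lambda\delta^2)$, which tends to zero.

The resulting triples are admissible. The in-plane displacements are uniformly bounded and converge to $u$ in measure, so the foundation term converges. Collecting the estimates, we obtain
$$\limsup_{n\to\infty}F_n\le F_0(u)+C_uh_*^{1/3}+C_{u,h_*}\rho.$$
Let $\rho\to0$, then $h_*\to0$, and take a diagonal sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion was proved in Section \ref{sec:4}. The second follows from Propositions \ref{prop:dense} and \ref{prop:upper} by a diagonal argument, together with the lower bound.
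\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Since $\UU\ne\emptyset$, Theorem \ref{thm:main} yields the existence of a minimizer of $F_0$, the convergence of the infima, and the convergence of almost minimizers. The minimum is positive because $\int_{J_u}b\dd\HH^1=2|\omega|$ for every $u\in\UU$.

Along a subsequence of almost minimizers, let $\mathfrak a$ and $\mathfrak b$ be the weak* limits of $\delta_n^2|\nabla^2w_n|^2\LL^2$ and $\delta_n^{-1}\LL^2\res\Delta_n$. Put $\mathfrak g=c_0|[u]|^{1/3}\HH^1\res J_u$. Proposition \ref{prop:lower}, applied with $t^{-1/3}\delta_n$ in place of $\delta_n$, gives
$$\mathfrak a+t\,\mathfrak b\ge t^{2/3}\mathfrak g\qquad\text{for all }t>0.$$
The convergence of the energies forces equality at $t=1$. Differentiating at $t=1$, we find $\mathfrak b=\frac23\mathfrak g$. Finally, $\frac23c_0=(16\pi^2)^{1/3}$.
\end{proof}

\end{document}
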